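\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.8cm]{geometry}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\A}{{\mathbb A}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\p}{{\mathfrak p}}
\newcommand{\q}{{\mathfrak q}}
\newcommand{\m}{{\mathfrak m}}
\newcommand{\fl}{{\mathfrak l}}
\newcommand{\cE}{{\mathcal E}}
\DeclareMathOperator{\nr}{nr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Gal}{Gal}
\newcommand{\head}[1]{\par\bigskip\begin{center}{\Large\bf #1}\end{center}\par\medskip}
\newcommand{\st}[1]{\par\medskip\noindent{\bf #1}\quad}

\begin{document}

\title{Twists of Prime Conductor and 2-adic Valuations of Toric Periods over Totally Real Fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
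\maketitle

\begin{center}{\Large\bf Abstract}\end{center}

Let $\pi$ be attached to a Hilbert newform of parallel weight two and trivial character over a totally real field $F$. We study the quadratic twists of $\pi$ which have prescribed components at finitely many places and ramify at exactly one further prime. If their root number is $-1$, and $[F:\Q]$ is odd or $\pi$ has a special component, we prove that a set of primes of positive density gives twists with a simple central zero. If it is $+1$, a set of positive density gives nonzero central values. No hypothesis is made on the representation modulo $2$. This proves the positive proportion form of Silverman's conjecture on prime twists for every modular elliptic curve over a totally real field of odd degree, and for every modular elliptic curve with a multiplicative prime over any totally real field. The main step shows that, in a family of toric periods on a definite quaternion algebra, the lowest $2$-adic valuation is reached at primes.

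\head{I. Introduction and Statement of Main Results}

Let $E:\ y^2=x^3+ax+b$ be an elliptic curve over $\Q$, with quadratic twists
$$E^{(d)}:\quad dy^2=x^3+ax+b .$$
A conjecture of Silverman (see [Ono], and [Kr-Li 2] for the form used here) predicts that one of $E^{(p)}$, $E^{(-p)}$ has rank zero for a positive proportion of the primes $p$, and that one of them has positive rank for a positive proportion. The same question may be asked over a totally real field, for twists by quadratic characters of prime conductor. For all square-free $d$ much more is now available: building on Smith [Smi], a proof of Goldfeld's conjecture over $\Q$ has been announced in [OA] (see also [Bu-Ti]). Those results do not decide the question, since the primes have density zero, and we do not use them.

In 1997, Hoffstein and Luo [Ho-Luo] found nonvanishing twists with a bounded number of prime factors. In 1998, Ono and Skinner [On-Sk] multiplied a form of half-integral weight by the theta series, which is $1$ modulo $2$, and applied Chebotarev's theorem to the coefficients of lowest $2$-adic valuation. This gives prime twists of rank zero once a suitable coefficient of prime index has been found. For central values at primes see also [Ch-Wa] for particular forms, and [Ga-Zh] under GRH.

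In rank one, Coates, Li, Tian and Zhai [CLTZ] extended in 2015 the classical argument of Heegner and Birch to twists with any given number of prime factors, under conditions on a cusp and on a supersingular prime. They asked for analogues valid for every curve. In 2019, Kriz and Li [Kr-Li 1, 2] proved Silverman's conjecture for curves over $\Q$ satisfying conditions on the $2$-torsion and on the $2$-adic logarithm of a Heegner point. Both works start from a point whose divisibility by $2$ is known. Such a point is not available for a general curve.

In this paper we work over totally real fields and need no such starting point. We reduce Heegner points at an auxiliary supersingular prime, as in [Be-Da] and [Co-Va]. This turns them into toric sums on a definite quaternion algebra, which count elements of trace zero, as in [Gro]. We then take the lowest $2$-adic valuation in the whole family, without knowing its value, and show that it is reached at primes. For this we combine the congruence of Ono and Skinner with trace identities for two-dimensional Galois representations. The use of such identities to pass from arbitrary indices to prime indices is due to Bella\"iche, for forms of integral weight over $\Q$ (see [Bel] and [BGS]).

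Throughout, $F$ is a totally real field with ring of integers $O$ and finite adeles $\A_f$. A prime is a finite place, $t\gg0$ means that $t$ is totally positive, and density means natural density.

\medskip
(A) Let $\pi$ be a cuspidal automorphic representation of $PGL_2$ over $F$ whose archimedean components are discrete series of weight $2$. Let $S$ be a finite set of places containing the archimedean places, the primes above $2$, and the primes where $\pi$ is ramified. For a character $\chi_v$ of $F_v^\times$ with $\chi_v^2=1$, put
$$w_v(\chi_v)=\chi_v(-1)\,\varepsilon(1/2,\pi_v\otimes\chi_v)\in\{\pm1\}.$$
We have $w_v=1$ when $\pi_v$ is unramified. So the root number of a global quadratic twist is
$$\varepsilon(1/2,\pi\otimes\chi)=\prod_{v\in S}w_v(\chi_v). \eqno(1.1)$$
At a real place, $w_v$ takes opposite values on the two characters. In rank one we need the condition
$$[F:\Q]\ \hbox{is odd, or}\ w_v\ \hbox{is not constant for some prime}\ v. \eqno({\rm H})$$
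It holds if some $\pi_v$ is special, because the Steinberg representation and its unramified quadratic twist have opposite signs.

\st{Theorem 1.1.} {\it Fix characters $\chi_v$ $(v\in S)$ with $\chi_v^2=1$, and define $r\in\{0,1\}$ by $\prod_{v\in S}w_v(\chi_v)=(-1)^r$. If $r=1$, assume {\rm(H)}. Then for every $\p$ in a set of primes of positive density there is a quadratic Hecke character $\chi$ of $F$ which has the components $\chi_v$ on $S$, is ramified at $\p$ and at no other prime outside $S$, and satisfies}
$$\ord_{s=1/2}L(s,\pi\otimes\chi)=r .$$

\st{Theorem 1.2.} {\it Let $E$ be a modular elliptic curve over $F$. Assume that $[F:\Q]$ is odd or that $E$ has multiplicative reduction at some prime. Let $r\in\{0,1\}$. Then every $\p$ in a set of primes of positive density is the finite part of the conductor of a quadratic character $\chi$ such that
$$\rank E^\chi(F)=\ord_{s=1}L(E^\chi/F,s)=r$$
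and the Tate--Shafarevich group of $E^\chi/F$ is finite.}

\st{Theorem 1.3.} {\it Let $E/\Q$ be any elliptic curve, of conductor $N$.

{\rm(1)} Let $m$ be a multiple of $8N$, let $a>0$ be prime to $m$, and let $\epsilon=\pm1$. For the primes $p\nmid m$ congruent to $a$ times a square modulo $m$, the curves $E^{(\epsilon p)}$ have a common root number $(-1)^r$, with $r\in\{0,1\}$. For a positive proportion of these primes, $E^{(\epsilon p)}$ has rank and analytic rank $r$. Both values of $r$ occur as $\epsilon$ and $a$ vary.

{\rm(2)} For every $k\ge1$ and $r\in\{0,1\}$ there are infinitely many square-free $d$ with exactly $k$ prime factors such that $E^{(d)}$ has rank and analytic rank $r$.}

\medskip
Condition (H) is what makes Heegner points available, and without it we prove nothing in rank one. The densities we obtain depend on the form, and we give no numerical lower bound for them.

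\medskip
(B) These theorems come from results on CM extensions, that is, totally imaginary quadratic extensions of $F$. Fix one, $K_0$, and a finite set $S$ of places containing the archimedean ones. A quadratic extension $K/F$ is {\it of type $(K_0,S)$} if $K\otimes F_v\cong K_0\otimes F_v$ for all $v\in S$. It is {\it of type $(K_0,S,\p)$} if moreover $\p\notin S$, and $K$ is ramified at $\p$ and at no other prime outside $S$. If $\eta$ is the character of $K/F$, write $L(s,\pi_K)=L(s,\pi)L(s,\pi\otimes\eta)$.

\st{Theorem 1.4.} {\it Let $\pi$ and $S$ be as in {\rm(A)}. Suppose that $K_0$ is ramified at some prime outside $S$ and that $\ord_{s=1/2}L(s,\pi_{K_0})\le1$. Then for every $\p$ in a set of primes of positive density there is a field $K$ of type $(K_0,S,\p)$ with}
$$\ord_{s=1/2}L(s,\pi_K)=\ord_{s=1/2}L(s,\pi_{K_0}).$$

Now let $B$ be a quaternion algebra over $F$, and let $S$ be any finite set of places containing the archimedean places, the primes above $2$, and the primes where $B$ is ramified. Let $\nr$ be the reduced norm, $V\subset B$ the space of elements of trace zero, and $G$ the algebraic group $B^\times/F^\times$. For $x\in V$ with $\nr(x)\gg0$, put $K_x=F[x]\cong F(\sqrt{-\nr(x)})$, and let $T_x\subset G$ be the torus $K_x^\times/F^\times$.

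An open compact subgroup $U=\prod U_v$ of $G(\A_f)$ is {\it $S$-standard} if $U_v$ is the image of $R_v^\times$ for a maximal order $R_v\cong M_2(O_v)$ whenever $v\notin S$, and $U_v$ is torsion-free for at least one prime $v\in S$. An element $h\in G(\A_f)$ is {\it adapted} to $x$ if $h_v^{-1}O_{K_x}h_v\subset R_v$ for all $v\notin S$. Put
$$C(x,h)=T_x(F)\backslash T_x(\A_f)/\bigl(T_x(\A_f)\cap hUh^{-1}\bigr),$$
a finite group. If $B$ is totally definite and $\varphi$ is a function from the finite set ${\cal X}=G(F)\backslash G(\A_f)/U$ to an abelian group, define the {\it toric sum}
$$I_\varphi(x,h)=\sum_{a\in C(x,h)}\varphi(ah). \eqno(1.2)$$
Let $v_2$ be the valuation of $\overline{\Q}_2$ with $v_2(2)=1$, and fix an isomorphism $\C\cong\overline{\Q}_2$.

\st{Theorem 1.5.} {\it Let $B$ be totally definite, let $U$ be $S$-standard, and let $\varphi:{\cal X}\to\Z$ be any function. Suppose that $I_\varphi(x_0,h_0)\ne0$, where $h_0$ is adapted to $x_0$ and $K_0=K_{x_0}$ is ramified at some prime outside $S$. Then for every $\p$ in a set of primes of positive density there is a pair $(x,h)$ such that $K_x$ is of type $(K_0,S,\p)$ and}
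$$v_2\bigl(I_\varphi(x,h)\bigr)\le v_2\bigl(I_\varphi(x_0,h_0)\bigr). \eqno(1.3)$$

\head{II. 2-adic Valuations of Toric Sums on\\ Definite Quaternion Algebras}

In this section the notation and hypotheses are those of Theorem 1.5. For a prime $\fl$ we write $\varpi_\fl$ for a uniformizer, viewed as an idele, and ${\rm N}\fl$ for its norm. Two known results will be used.

\st{Proposition A} (Jacquet--Langlands [Ja-La]; Carayol, Wiles, Taylor, see [Tay]). {\it Let $\Sigma$ be a finite set of primes containing those of $S$, and let $J=J_\Sigma\prod_{v\notin\Sigma}R_v^\times$ be open and compact in $B^\times(\A_f)$. For an integral ideal $\m$ prime to $\Sigma$, let ${\bf T}(\m)$ be the Hecke operator defined by the elements of $\prod_{v\notin\Sigma}R_v$ whose reduced norm generates $\m$. The finite-dimensional space of complex functions on $B^\times\backslash B^\times(\A_f)/J$ has a basis of functions $f$ satisfying
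$${\bf T}(\m)f=\lambda(\m)f,\qquad f(gy)=\omega(y)f(g)\quad(y\in\A_f^\times).$$
For each of them $\lambda$ is multiplicative, and there is a continuous $\rho:\Gal(\overline F/F)\to GL_2(\overline\Q_2)$, unramified at the primes $\fl\notin\Sigma$, with}
$$\lambda(\fl^d)=\tr\Sym^d\rho({\rm Frob}_\fl),\qquad \det\rho({\rm Frob}_\fl)=\omega(\varpi_\fl)\,{\rm N}\fl .$$

(For the functions which factor through $\nr$, the representation $\rho$ is a sum of two characters given by class field theory.)

\st{Lemma B} (Chevalley [Che, Th\'eor\`eme 1]). {\it Given positive integers $n$ and $b$, there is a positive integer $D$ prime to $b$ such that every unit of $O$ congruent to $1$ modulo $D$ is the $n$-th power of a unit.}

\st{Lemma 2.1.} {\it In proving Theorem 1.5 we may assume that every field of type $(K_0,S)$ is ramified at some prime outside $S$.}

\st{Proof.} Only finitely many quadratic extensions are unramified outside $S$, and $K_0$ is not one of them. For each of them, add to $S$ a prime which is unramified in $K_0$ and splits in exactly one of the two fields. Call the new set $S^+$. A field of type $(K_0,S^+)$ is ramified outside $S$ but not on $S^+\setminus S$, so it is ramified outside $S^+$. The hypotheses of the theorem hold for $S^+$, and type $(K_0,S^+,\p)$ implies type $(K_0,S,\p)$. \qed

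\medskip
We make this assumption from now on. Put $t_0=\nr(x_0)$. Choose $y_0\in\A_f^\times$, equal to $1$ on $S$, with $\ord_v(t_0y_0^2)\in\{0,1\}$ for $v\notin S$. Put $e=y_0h_0^{-1}x_0h_0\in V(\A_f)$. For each prime $v\in S$ choose a torsion-free open subgroup $W_v\subset O_v^\times$, and define
$$\Omega_v=\{s\,u e_vu^{-1}:\ s\in W_v,\ u\in U_v\}\quad(v\in S),\qquad \Omega_v=R_v\cap V_v\quad(v\notin S).$$
For $v\in S$ the set $\Omega_v$ is compact and does not contain $0$. It is open in $V_v$, because the differential of $(s,u)\mapsto s\,ue_vu^{-1}$ at the identity has image $F_ve_v+[V_v,e_v]=V_v$. Thus $\Omega=\prod\Omega_v$ is open and compact in $V(\A_f)$ and stable under conjugation by $U$. It contains $e$, since $h_0$ is adapted to $x_0$.

Put $\Lambda=\widehat O+\Omega\subset B(\A_f)$. For $v\notin S$ we have $\Lambda_v=R_v$, as $v\nmid2$. For $t\in F$ and $y\in\A_f^\times$ define
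$$c(t,y)=\sum_{h\in\cal X}\varphi(h)\,\#\{x\in V:\ \nr(x)=t,\ yh^{-1}xh\in\Omega\},$$
$$a(t,y)=\sum_{h\in\cal X}\varphi(h)\,\nu_h(t,y),\qquad \nu_h(t,y)=\#\{b\in B:\ \nr(b)=t,\ yh^{-1}bh\in\Lambda\}.$$
These cardinalities are finite since $B$ is totally definite, and they depend only on the class of $h$.

\st{Lemma 2.2.} {\it {\rm(1)} If $c(t,y)\neq0$, then $t\gg0$, the field $F(\sqrt{-t})$ is of type $(K_0,S)$, the idele $ty^2$ is integral outside $S$, and $c(t,y)$ is a finite sum of terms $I_\varphi(x,h)$ with $\nr(x)=t$.

{\rm(2)} $c(t_0,y_0)=I_\varphi(x_0,h_0)$.}

\st{Proof.} If $\nr(x)=t$ and $yh^{-1}xh\in\Omega$, then $x\ne0$, so $t\gg0$. Also $ty_v^2\in t_0W_v^2$ for the primes $v\in S$, and $ty_v^2\in O_v$ for $v\notin S$. This gives the first three assertions of (1).

The groups $G(F)\cap hUh^{-1}$ are finite and torsion-free, so $G(F)$ acts freely on $G(\A_f)/U$. Hence $c(t,y)$ is the sum of $\varphi(h)$ over the $G(F)$-orbits of pairs $(x,hU)$ with $\nr(x)=t$ and $yh^{-1}xh\in\Omega$. By the Skolem--Noether theorem all $x\in V$ of norm $t$ are conjugate. Fix one of them; its stabilizer is $T_x(F)$. Then the sum runs over
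$$T_x(F)\backslash\{hU:\ yh^{-1}xh\in\Omega\},$$
and the $T_x(\A_f)$-orbit of $hU$ contributes $I_\varphi(x,h)$. This proves (1).

The map $h\mapsto yh^{-1}xh$ sends these $T_x(\A_f)$-orbits injectively to the $U$-conjugacy classes in $\Omega$ of norm $ty^2$. For (2) it is therefore enough to show that every element of $\Omega$ of norm $\nr(e)$ is $U$-conjugate to $e$. At a prime $v\in S$, the equality $\nr(s\,ue_vu^{-1})=\nr(e_v)$ gives $s^2=1$, so $s=1$. At $v\notin S$, a matrix in $M_2(O_v)$ whose determinant has valuation at most $1$ is nonzero modulo $v$. If its trace is zero, it is then not scalar modulo $v$, because $v\nmid 2$. So it has a cyclic vector and is $GL_2(O_v)$-conjugate to its companion matrix. \qed

\medskip
We may now define the lowest valuation of the family:
$$\mu=\min_{t\in F,\ y\in\A_f^\times}v_2\bigl(c(t,y)\bigr)\ \le\ v_2\bigl(I_\varphi(x_0,h_0)\bigr)<\infty. \eqno(2.1)$$

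\st{Lemma 2.3.} {\it For all $t$ and $y$ we have $a(t,y)\equiv c(t,y)\pmod{2^{\mu+1}}$.}

\st{Proof.} Write $b=s+x$ with $s\in F$ and $x\in V$. Then $\nr(b)=s^2+\nr(x)$, so
$$a(t,y)=\sum_{s\in F\cap y^{-1}\widehat O}c(t-s^2,y).$$
Every term is divisible by $2^\mu$, and the terms for $s$ and $-s$ are equal. \qed

\medskip
Fix $(t_1,y_1)$ with $v_2(c(t_1,y_1))=\mu$, and put $m_1=t_1y_1^2$. By Lemma 2.2, $m_1$ is integral outside $S$. Let $\fl_1,\dots,\fl_k$ be the primes outside $S$ at which $d_j=\ord_{\fl_j}(m_1)$ is positive. By Lemmas 2.1 and 2.2, the field $F(\sqrt{-t_1})$ is ramified outside $S$, so some $d_j$ is odd. We number the primes so that $d_1$ is odd.

Let $\cE_0$ be the group of units of $O$ lying in $W_v$ for every prime $v\in S$. It has finite index in $O^\times$, it does not contain $-1$, and $\cE_0\Lambda=\Lambda$. By Lemma B with $n=2[O^\times:\cE_0]$, there is an integer $D$ prime to $\fl_1\cdots\fl_k$ such that
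$$\cE:=\{u\in O^\times:\ u\equiv1\ ({\rm mod}\ D)\}\subset\cE_0^2. \eqno(2.2)$$
Let $\Sigma$ consist of the primes in $S$ and the primes dividing $D$. Note that $m_1$ is a unit on $\Sigma\setminus S$. Put
$$W'=\Bigl\{s\in\prod_{v\in\Sigma}O_v^\times:\ s\equiv1\ ({\rm mod}\ D)\Bigr\},\qquad \widehat W=W'\times\prod_{v\notin\Sigma}O_v^\times .$$
Call $(t,y)$ {\it admissible} if $t\gg0$, the $\Sigma$-component of $ty^2$ lies in $m_{1,\Sigma}W'$, and $ty^2$ is integral outside $\Sigma$. In that case let $\m(t,y)$ be the ideal generated by the components of $ty^2$ outside $\Sigma$. The pair $(t_1,y_1)$ is admissible, with ideal $\prod\fl_j^{d_j}$.

\st{Lemma 2.4.} {\it There are finitely many systems $(\lambda_i,\omega_i,\rho_i)$ as in Proposition A, and constants $c_i$, such that for every admissible pair}
$$a(t,y)=\sum_i c_i\,\lambda_i\bigl(\m(t,y)\bigr)\,\omega_i(y)^{-1}. \eqno(2.3)$$

\st{Proof.} It suffices to obtain such a formula for $\nu_h(t,y)$, with $h\in B^\times(\A_f)$ fixed. The set
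$$Y=\{g\in\Lambda_\Sigma:\ \nr(g)\in m_{1,\Sigma}W'\}$$
is open and compact in $\prod_{v\in\Sigma}B_v^\times$. Choose an open compact subgroup $J_\Sigma$ with $J_\Sigma YJ_\Sigma=Y$. Take it so small that each scalar $s\in J_\Sigma$ lies in $W'$ and has $s_v\in W_v$ for the primes $v\in S$. Let $J$ be as in Proposition A.

Let $(t,y)$ be admissible, with ideal $\m$. Let $Y(\m)$ be the product of $Y$ and the set defining ${\bf T}(\m)$. It defines the operator
$$\bigl([Y(\m)]f\bigr)(g)=\sum_{g'\in Y(\m)/J}f(gg'),\qquad [Y(\m)]=[Y(1)]\,{\bf T}(\m).$$
Write $\delta_g$ for the characteristic function of $B^\times gJ$, and put
$${\cal B}=\{b\in B^\times:\ yh^{-1}bh\in Y(\m)\},\qquad \Gamma_h=B^\times\cap hJh^{-1}.$$
We have $hg'\in B^\times hyJ$ if and only if $g'J=yh^{-1}bhJ$ for some $b\in B^\times$, and then $b\Gamma_h$ is unique. Thus
$$\bigl([Y(\m)]\delta_{hy}\bigr)(h)=\#({\cal B}/\Gamma_h). \eqno(2.4)$$

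Since $F^\times\cap\widehat W=\cE$, the set $\cal B$ consists of the $b$ with $yh^{-1}bh\in\Lambda$ and $\nr(b)\in t\cE$. Let $\cE_1=\{u\in\cE_0:\ u^2\in\cE\}$. By (2.2), squaring is a bijection $\cE_1\to\cE$. Hence $\cE_1$ acts freely on $\cal B$, and each orbit contains exactly one element of norm $t$. So $\#({\cal B}/\cE_1)=\nu_h(t,y)$.

The group $Z=F^\times\cap J$ is a subgroup of finite index in $\cE_1$. It also has finite index in $\Gamma_h$, because $B$ is totally definite. Counting ${\cal B}/Z$ in two ways and using (2.4), we get
$$\nu_h(t,y)=\frac{[\Gamma_h:Z]}{[\cE_1:Z]}\,\bigl([Y(\m)]\delta_{hy}\bigr)(h).$$
The first factor does not depend on $(t,y)$. Finally write $\delta_h=\sum f_i$ with eigenfunctions $f_i$ as in Proposition A. Since $\delta_{hy}(g)=\delta_h(gy^{-1})$, we have
$$\bigl([Y(\m)]\delta_{hy}\bigr)(h)=\sum_i\bigl([Y(1)]f_i\bigr)(h)\,\lambda_i(\m)\,\omega_i(y)^{-1}.$$
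This has the required form. \qed

\st{Lemma 2.5.} {\it Let $g_1,\dots,g_k$ be elements of a group, and let $d_1,\dots,d_k$ be positive integers with $d_1$ odd. For every two-dimensional representation $\rho$ over $\overline\Q_2$,
$$\prod_{j=1}^k\tr\Sym^{d_j}\rho(g_j)=\sum_{\bf n}\tr\rho\bigl(g_1^{d_1-2n_1}\cdots g_k^{d_k-2n_k}\bigr)\prod_{j=1}^k\det\rho(g_j)^{n_j},$$
where ${\bf n}=(n_1,\dots,n_k)$ runs over the integer vectors with $0\le n_1<d_1/2$ and $0\le n_j\le d_j$ for $j\ge2$.}

\st{Proof.} For an invertible $2\times2$ matrix $g$ we have
$$\tr\Sym^d(g)=\sum_{0\le n<d/2}\det(g)^n\tr(g^{d-2n})\quad(d\ \hbox{odd}),$$
$$\tr\Sym^d(g)\cdot{\rm Id}=\sum_{n=0}^d\det(g)^ng^{d-2n}\quad(\hbox{any}\ d).$$
Both are clear for diagonal $g$, and so hold in general by density. Apply the first to $\rho(g_1)$. Then, for $j=2,\dots,k$ in turn, move the scalar $\tr\Sym^{d_j}\rho(g_j)$ inside the trace and apply the second. \qed

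\st{Proof of Theorem 1.5.} Let $\cal G$ be the Galois group of the maximal extension of $F$ unramified at the primes outside $\Sigma$. Let $g_j\in\cal G$ be a Frobenius element at $\fl_j$. For $\bf n$ as in Lemma 2.5 put
$$u_{\bf n}=g_1^{d_1-2n_1}\cdots g_k^{d_k-2n_k},\qquad y_{\bf n}=y_1\prod_j\varpi_{\fl_j}^{-n_j},\qquad \Phi_{\bf n}(g)=\sum_ic_i\,\omega_i(y_{\bf n})^{-1}\tr\rho_i(g).$$
Each $\Phi_{\bf n}$ is a continuous class function on $\cal G$. By (2.3), Proposition A and Lemma 2.5,
$$a(t_1,y_1)=\sum_{\bf n}\Phi_{\bf n}(u_{\bf n})\prod_j({\rm N}\fl_j)^{n_j}.$$
The left side has valuation $\mu$ by Lemma 2.3. So we may fix $\bf n$ with $v_2(\Phi_{\bf n}(u_{\bf n}))\le\mu$.

Let $H$ be the ray class field with Galois group $\A_f^\times/F_+^\times\widehat W$, where $F_+^\times$ is the group of totally positive elements. The set
$${\cal D}=\{g\in{\cal G}:\ v_2(\Phi_{\bf n}(g))\le\mu,\ \ g|_H=u_{\bf n}|_H\}$$
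is open, closed and stable under conjugation, and it contains $u_{\bf n}$. By Chebotarev's theorem, the primes $\p\notin\Sigma$ with ${\rm Frob}_\p\in\cal D$ have positive density.

Let $\p$ be such a prime. The condition on $H$ gives an $\alpha\in F_+^\times$ with
$$\alpha\prod_j\varpi_{\fl_j}^{d_j-2n_j}\in\varpi_\p\widehat W .$$
Put $t=\alpha t_1$. Then
$$t\,y_{\bf n}^2\in m_{1,\Sigma}\,\varpi_\p\,\widehat W. \eqno(2.5)$$
Thus $(t,y_{\bf n})$ is admissible with ideal $\p$, and (2.3) gives $a(t,y_{\bf n})=\Phi_{\bf n}({\rm Frob}_\p)$. This has valuation at most $\mu$. By Lemma 2.3, so has $c(t,y_{\bf n})$.

By Lemma 2.2 there is a pair $(x,h)$ with $\nr(x)=t$ and $v_2(I_\varphi(x,h))\le\mu$, and $K_x$ is of type $(K_0,S)$. By (2.5), $\p$ is the only prime outside $S$ at which $t$ has odd valuation. So $K_x$ is of type $(K_0,S,\p)$, and (1.3) follows from (2.1). \qed

\head{III. Heegner Points and Twists of Prime Conductor}

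Now let $\pi$ and $S$ be as in part (A) of Section I. We use three known results.

\st{Proposition C} (Friedberg--Hoffstein [Fr-Ho, Theorem B]). {\it Let $\chi_v$ $(v\in S)$ be characters with $\chi_v^2=1$ and $\prod_{v\in S}w_v(\chi_v)=(-1)^r$, where $r\in\{0,1\}$. Then infinitely many quadratic Hecke characters $\chi$ have these components and satisfy $\ord_{s=1/2}L(s,\pi\otimes\chi)=r$.}

\medskip
Let $K_0$ be a CM extension with character $\eta_0$, and let $\Delta$ be the set of places with $w_v(1)\ne w_v(\eta_{0,v})$. It lies in $S$ and contains all archimedean places. By (1.1), the root number of $L(s,\pi_K)$ is $(-1)^{\#\Delta}$ for every $K$ of type $(K_0,S)$.

If $\#\Delta$ is even, let $B$ be the totally definite quaternion algebra ramified at $\Delta$. If $\#\Delta$ is odd, fix a real place $\tau$ and an embedding $\overline F\subset\C$ above it, and let $B$ be ramified at $\Delta\setminus\{\tau\}$. In both cases every field of type $(K_0,S)$ embeds in $B$.

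In the odd case there is a projective Shimura curve $X_U$ over $F$ whose complex points, apart from possible cusps, are
$$G(F)\backslash(\C\setminus\R)\times G(\A_f)/U .$$
Let $z_x\in\C\setminus\R$ be a fixed point of $T_x(F)$. For an $F$-morphism $f$ from $X_U$ to an abelian variety $A$, put
$$P_f(x,h)=\sum_{a\in C(x,h)}f([z_x,ah]).$$
By Shimura's reciprocity law, $P_f(x,h)\in A(K_x)$.

\st{Proposition D} (Waldspurger [Wal]; Gross--Zagier, Yuan--Zhang--Zhang [YZZ, \S1.3]).

{\it {\rm(1)} Suppose $L(1/2,\pi_{K_0})\ne0$. There are an $S$-standard group $U$, a function $\varphi:{\cal X}\to\C$, an element $x_0$ with $K_{x_0}\cong K_0$, and $h_0$ adapted to $x_0$, such that $I_\varphi(x_0,h_0)\neq0$ and the following holds. If $K_x$ is of type $(K_0,S)$ and $I_\varphi(x,h)\ne0$ for some $h$, then $L(1/2,\pi_{K_x})\ne0$.

{\rm(2)} Suppose $L(s,\pi_{K_0})$ has a simple zero at $1/2$. There is an abelian variety $A/F$ for which $M={\rm End}_F(A)\otimes\Q$ is a field of degree $\dim A$. There are an $S$-standard group $U$, a morphism $f:X_U\to A$, an element $x_0$ with $K_{x_0}\cong K_0$, and $h_0$ adapted to $x_0$, such that $P_f(x_0,h_0)$ has infinite order and the following holds. If $K_x$ is of type $(K_0,S)$ and $P_f(x,h)$ has infinite order for some $h$, then $L'(1/2,\pi_{K_x})\ne0$.}

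\medskip
Here $\varphi$ and $f$ are vectors in the Jacquet--Langlands transfer of $\pi$, and $f$ kills the Hodge class. That they can be taken spherical outside $S$, with $h_0$ adapted, is the Gross--Prasad theory of test vectors; see [CST, Theorems 1.5 and 1.8] with trivial character. Shrinking $U$ on $S$ only multiplies the sums by positive integers. In (2) the formula of [YZZ] is an identity in $M\otimes\C$. The $M\otimes\R$-valued height of a point of infinite order is nonzero in every component, which gives the last assertion.

In the situation of (2), let $\q\notin S$ be a prime of good reduction for $A$. Fix a place of $\overline F$ above $\q$, with residue field $\F$. A superscript $\q$ means that the component at $\q$ is omitted. Let $B'$ be the totally definite algebra ramified at $\Delta\cup\{\q\}$, with $V'$ and $G'$ defined as before. Let $\Gamma\subset G'(F)$ be the image of the elements whose reduced norm has even valuation at $\q$. Finally let
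$${\cal C}\subset G(F)\backslash(\C\setminus\R)\times G(\A_f)/U_\q$$
be the set of classes $[z_x,g]$ with $\q$ inert in $K_x$. The group $G(\A_f^\q)$ acts on $\cal C$ on the right.

\st{Proposition E} (Carayol [Car, \S11]; see [Zha 2, \S5] and [Co-Va, \S3]). {\it There are an isomorphism $B'(\A_f^\q)\cong B(\A_f^\q)$, a $G(\A_f^\q)$-equivariant map
$${\rm red}:{\cal C}\longrightarrow\Gamma\backslash G(\A_f^\q),$$
and a map $\bar f:\Gamma\backslash G(\A_f^\q)/U^\q\to A(\F)$, such that $f(P)$ reduces to $\bar f({\rm red}\,P)$ for every $P\in\cal C$.}

\medskip
Indeed, the Shimura curves of maximal level at $\q$ and small level elsewhere have smooth models, compatible with the Hecke action away from $\q$. The points of $\cal C$ have supersingular reduction, and $\Gamma\backslash G(\A_f^\q)$ is the set of supersingular points of the tower modulo the centre. The map $f$ extends to the smooth model by the N\'eron property, and this gives $\bar f$. For $F=\Q$ these facts are classical.

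Let $U'_\q$ be the image of the units of the maximal order of $B'_\q$, and put $U'=U'_\q U^\q$. This group is $(S\cup\{\q\})$-standard. The subgroup $U'_\q$ has index $2$ in $G'(F_\q)$, the group $G'(F)$ maps onto the quotient, and $\Gamma=G'(F)\cap U'_\q$. Hence
$$\Gamma\backslash G(\A_f^\q)/U^\q=G'(F)\backslash G'(\A_f)/U',$$
and the toric sums $I_{\bar f}(x',h')\in A(\F)$ are defined by (1.2).

\st{Lemma 3.1.} {\it Let $K$ be of type $(K_0,S)$, with $\q$ inert in $K$.

{\rm(1)} If $K_x\cong K$ and $h$ is adapted to $x$, then $P_f(x,h)$ reduces to a sum $I_{\bar f}(x',h')$ with $K_{x'}\cong K$ and $h'$ adapted to $x'$.

{\rm(2)} Every sum $I_{\bar f}(x'',h'')$ with $K_{x''}\cong K$ is the reduction of some $P_f(x,h)$ with $K_x\cong K$.}

\st{Proof.} Take $x\in V$ with $K_x\cong K$, and $g\in G(F_\q)$ with $g^{-1}O_{K_x}g\subset R_\q$. Since $\q$ is inert, $T_x(F_\q)\subset gU_\q g^{-1}$. Put $P=[z_x,g]\in\cal C$. For $a\in T_x(F)$ we have
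$$P\cdot a^\q=[a^{-1}z_x,\ a_\q^{-1}g]=P .$$
Write ${\rm red}\,P=\Gamma g_1$. By equivariance, $g_1a^\q g_1^{-1}\in\Gamma$. Taking $a=1+x$, we get $g_1(1+x)g_1^{-1}=sb$ in $B(\A_f^\q)$, with a scalar idele $s$ and $b\in B'^\times$. Reduced traces give $2=s\tr(b)$, so $s\in F^\times$. Therefore $x'=g_1xg_1^{-1}$ lies in $V'$, and $\nr(x')=\nr(x)$.

For $h^\q\in G(\A_f^\q)$, the components at $\q$ do not contribute to $C(x,gh^\q)$ or to $C(x',g_1h^\q)$. So $a\mapsto g_1ag_1^{-1}$, for $a\in T_x(\A_f^\q)$, identifies these two groups. Since
$${\rm red}(P\cdot ah^\q)=\Gamma\,(g_1ag_1^{-1})\,g_1h^\q,$$
we conclude that
$$P_f(x,gh^\q)\quad\hbox{reduces to}\quad I_{\bar f}(x',g_1h^\q). \eqno(3.1)$$
Taking $g=h_\q$ proves (1).

For (2), note that a toric sum is unchanged when $(x'',h'')$ is replaced by $(\beta x''\beta^{-1},\beta h'')$ with $\beta\in G'(F)$. So we may assume $h''_\q\in U'_\q$, and then $h''\in G(\A_f^\q)$. By the Skolem--Noether theorem there are $\beta,j\in B'^\times$ with $\beta K_{x'}\beta^{-1}=K_{x''}$ and $jx'j^{-1}=-x'$. As $B'_\q$ is a division algebra, $j^2\in F^\times$ is not a norm from the unramified extension $K_\q$. So $\nr(j)=-j^2$ has odd valuation at $\q$. Replacing $\beta$ by $\beta j$ if necessary, we may assume that $\beta$ maps into $\Gamma$. Then
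$$I_{\bar f}(x'',h'')=I_{\bar f}\bigl(x',(\beta^\q)^{-1}h''\bigr),$$
and (3.1) applies with $h^\q=g_1^{-1}(\beta^\q)^{-1}h''$. \qed

\medskip
The next lemma is the usual Kummer argument for choosing an auxiliary prime, carried out at $2$.

\st{Lemma 3.2.} {\it Let $A$ be as in Proposition D, let $K$ be a CM extension of $F$, and let $P\in A(K)$ have infinite order. Then the reduction of $P$ has even order at infinitely many primes $\q$ inert in $K$.}

\st{Proof.} Let $c$ be complex conjugation. For some $\epsilon=\pm1$ the point $Q=P+\epsilon\,cP$ has infinite order, and $cQ=\epsilon Q$. At an inert prime of good reduction, $P$ and $cP$ reduce to conjugate points, which have the same order. So it suffices to prove the lemma for $Q$.

Put $L=K(A[2^\infty])$. Choose points $Q_n$ with $Q_0=Q$ and $2Q_{n+1}=Q_n$, and consider the homomorphism
$$\kappa:\Gal(\overline F/L)\longrightarrow T_2A,\qquad \kappa(\sigma)=(\sigma Q_n-Q_n)_n .$$
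By Bogomolov [Bog], $\Gal(L/K)$ contains a homothety $u\ne1$, and then $u-1$ kills $H^1(\Gal(L/K),T_2A)$. The Kummer class of $Q$ in $H^1(K,T_2A)$ is not torsion. Hence its restriction $\kappa$ is not zero.

For $\gamma\in\Gal(\overline F/F)$ we have $\kappa(\gamma\sigma\gamma^{-1})=\pm\gamma\kappa(\sigma)$, with the sign given by $\gamma Q=\pm Q$. So the image of $\kappa$ spans a nonzero Galois submodule of $T_2A\otimes\Q_2$. By Faltings [Fal], this submodule is cut out by a nonzero idempotent of $M\otimes\Q_2$. The $\epsilon$-eigenspace of $c$ on $H_1(A(\C),\Q)$ is a nonzero $M$-vector space, so after tensoring with $\Q_2$ it is not killed by that idempotent. Consequently $(1+\epsilon c)\kappa(\sigma)\ne0$ for some $\sigma$.

Put $\gamma=c\sigma$. Then $\gamma^2=(c\sigma c^{-1})\sigma$ fixes $L$, and $\kappa(\gamma^2)=(1+\epsilon c)\kappa(\sigma)\neq0$. Choose $n$ with $\gamma^2Q_n\ne Q_n$. The field $K(A[2^n],Q_n)$ is Galois over $F$. Infinitely many odd primes $\q$ of good reduction have $\gamma$ as a Frobenius element in it, and they are inert in $K$. The Frobenius over $K$ is $\gamma^2$, which fixes $A[2^n]$ and therefore moves every solution of $2^nQ'=Q$. So the reduction of $Q$ is not in $2^nA(O_K/\q O_K)$, and its order is even. \qed

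\st{Proof of Theorem 1.4.} First suppose $L(1/2,\pi_{K_0})\neq0$, and take the data of Proposition D(1). Choose a $\Q$-linear map $\ell:\C\to\Q$ with $\ell(I_\varphi(x_0,h_0))\ne0$, scaled so that $\ell\circ\varphi$ takes integer values. Theorem 1.5 for $\ell\circ\varphi$ gives, for a set of $\p$ of positive density, a pair $(x,h)$ with $K_x$ of type $(K_0,S,\p)$ and $\ell(I_\varphi(x,h))\neq0$. Hence $L(1/2,\pi_{K_x})\ne0$.

Now suppose that the zero is simple, and take the data of Proposition D(2). By Northcott's theorem, $A$ has only finitely many torsion points of degree at most $2$ over $F$. Multiply $f$ by a positive integer which kills them all. After this,
$$\hbox{every}\ P_f(x,h)\ \hbox{is either zero or of infinite order.} \eqno(3.2)$$

By Lemma 3.2, choose a prime $\q\notin S$ of good reduction, inert in $K_0$, at which $P_f(x_0,h_0)$ reduces to a point of even order. By Lemma 3.1(1) this point is $I_{\bar f}(x_0',h_0')$, with $K_{x_0'}\cong K_0$ and $h_0'$ adapted to $x'_0$. The values of $\bar f$ generate a finite subgroup of $A(\F)$. So for some $n$ there is a homomorphism $\ell$ from this subgroup to $\Z/2^n\Z$ which does not kill $I_{\bar f}(x_0',h_0')$. Lift $\ell\circ\bar f$ to an integer-valued function $\varphi$. Then
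$$v_2\bigl(I_\varphi(x_0',h_0')\bigr)<n .$$

Apply Theorem 1.5 to $B'$, $S\cup\{\q\}$, $U'$ and $\varphi$. For every $\p$ in a set of positive density we obtain a pair $(x'',h'')$ such that $K=K_{x''}$ is of type $(K_0,S\cup\{\q\},\p)$ and $v_2(I_\varphi(x'',h''))<n$. In particular $I_{\bar f}(x'',h'')\ne0$. The prime $\q$ is inert in $K$, so $K$ is also of type $(K_0,S,\p)$.

By Lemma 3.1(2), some $P_f(x,h)$ with $K_x\cong K$ has nonzero reduction. By (3.2) it has infinite order, so $L'(1/2,\pi_K)\ne0$ by Proposition D(2). The root number of $L(s,\pi_K)$ is $-1$, so the zero is simple. \qed

\st{Proof of Theorem 1.1.} Put $\xi_v=\chi_v\cdot{\rm sgn}$ at the real places and $\xi_v=\chi_v$ at the primes of $S$, with one exception. If $r=1$ and $[F:\Q]$ is even, use (H) to change $\xi_v$ at one prime so that $w_v(\xi_v)=-w_v(\chi_v)$; such a prime lies in $S$. Write $\prod_{v\in S}w_v(\xi_v)=(-1)^{r'}$ with $r'\in\{0,1\}$. If $r=1$ then $r'=0$. So in all cases $r+r'\le1$.

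By Proposition C there is a quadratic character $\xi$ with these components and $\ord_{s=1/2}L(s,\pi\otimes\xi)=r'$. Let $S'$ be the union of $S$ and the primes where $\xi$ ramifies. Apply Proposition C to $S'$, with the components $\chi_v$ on $S$ and the trivial character on $S'\setminus S$. The sign is still $(-1)^r$, so we get infinitely many $\chi_0$ with $\ord_{s=1/2}L(s,\pi\otimes\chi_0)=r$. Choose one which is ramified outside $S'$.

The character $\xi\chi_0$ is odd at every real place. It therefore defines a CM extension $K_0$, which is ramified outside $S'$. The function
$$L\bigl(s,(\pi\otimes\xi)_{K_0}\bigr)=L(s,\pi\otimes\xi)\,L(s,\pi\otimes\chi_0)$$
has order $r+r'\le1$ at $1/2$. Theorem 1.4 for $\pi\otimes\xi$ and $S'$ gives, for a set of $\p$ of positive density, a field $K$ of type $(K_0,S',\p)$ with the same order of vanishing. Let $\eta$ be its character, and put $\chi=\xi\eta$.

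Then $\chi$ agrees with $\chi_0$ on $S'$, and outside $S'$ it is ramified exactly at $\p$. So $\chi$ has the required components and ramification. Moreover $\ord_{s=1/2}L(s,\pi\otimes\chi)=(r+r')-r'=r$. \qed

\st{Proof of Theorem 1.2.} Let $\pi$ be attached to $E$. It satisfies (H), since $\pi_v$ is special at a prime of multiplicative reduction. Take $\chi_v=1$ at the primes of $S$, and choose the archimedean $\chi_v$ so that the product in (1.1) is $(-1)^r$. Theorem 1.1 gives the characters $\chi$ and the analytic rank. A multiplicative prime of $E$ remains multiplicative for $E^\chi$.

By the theorem of Gross--Zagier and Kolyvagin, in the form proved by Zhang [Zha 1, Theorem A], a modular elliptic curve of analytic rank at most one has rank equal to its analytic rank and finite Tate--Shafarevich group, provided that $[F:\Q]$ is odd or some prime divides the conductor exactly once. This applies to $E^\chi$. \qed

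\st{Proof of Theorem 1.3.} The curve $E$ is modular [BCDT]. Let $S$ consist of $\infty$ and the primes dividing $m$, and let $\chi_v$ be the character of $\Q_v(\sqrt{\epsilon a})/\Q_v$ for $v\in S$. Let $d$ be square-free. The character of $\Q(\sqrt d)$ has these components and is ramified outside $S$ exactly at $p$ if and only if $d=\epsilon p$ with $p$ congruent to $a$ times a square modulo $m$. So (1) follows from (1.1), Theorem 1.1 and the theorem of Gross--Zagier and Kolyvagin. The choices $(\epsilon,a)=(1,1)$ and $(-1,m-1)$ give components which differ only at $\infty$, and hence give opposite root numbers.

For (2), apply (1) to $E^{(d_0)}$, where $d_0$ is a product of $k-1$ distinct primes. \qed

\head{References}
\begin{description}\small

\item[{[BCDT]}] C. Breuil, B. Conrad, F. Diamond and R. Taylor, On the modularity of elliptic curves over $\Q$: wild 3-adic exercises, J. Amer. Math. Soc. 14 (2001), 843--939.

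\item[{[Be-Da]}] M. Bertolini and H. Darmon, Euler systems and Jochnowitz congruences, Amer. J. Math. 121 (1999), 259--281.

\item[{[Bel]}] J. Bella\"iche, Image of pseudo-representations and coefficients of modular forms modulo $p$, Adv. Math. 353 (2019); arXiv:1505.01216.

\item[{[BGS]}] J. Bella\"iche, B. Green and K. Soundararajan, Nonzero coefficients of half-integral weight modular forms mod $\ell$, Res. Math. Sci. 5 (2018); arXiv:1704.07440.

\item[{[Bog]}] F. A. Bogomolov, Sur l'alg\'ebricit\'e des repr\'esentations $l$-adiques, C. R. Acad. Sci. Paris 290 (1980), A701--A703.

\item[{[Bu-Ti]}] A. Burungale and Y. Tian, A rank-zero 2-converse to the Gross--Zagier and Kolyvagin theorem, arXiv:2611.11566.

\item[{[Car]}] H. Carayol, Sur la mauvaise r\'eduction des courbes de Shimura, Compositio Math. 59 (1986), 151--230.

\item[{[Che]}] C. Chevalley, Deux th\'eor\`emes d'arithm\'etique, J. Math. Soc. Japan 3 (1951), 36--44.

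\item[{[Ch-Wa]}] M. Chida and S. Wakatsuki, Non-vanishing theorems for prime twists of some modular $L$-functions, arXiv:2310.19496.

\item[{[CLTZ]}] J. Coates, Y. Li, Y. Tian and S. Zhai, Quadratic twists of elliptic curves, Proc. London Math. Soc. 110 (2015), 357--394.

\item[{[Co-Va]}] C. Cornut and V. Vatsal, CM points and quaternion algebras, Doc. Math. 10 (2005), 263--309.

\item[{[CST]}] L. Cai, J. Shu and Y. Tian, Explicit Gross--Zagier and Waldspurger formulae, Algebra Number Theory 8 (2014), 2523--2572.

\item[{[Fal]}] G. Faltings, Endlichkeitss\"atze f\"ur abelsche Variet\"aten \"uber Zahlk\"orpern, Invent. Math. 73 (1983), 349--366.

\item[{[Fr-Ho]}] S. Friedberg and J. Hoffstein, Nonvanishing theorems for automorphic $L$-functions on $GL(2)$, Ann. of Math. 142 (1995), 385--423.

\item[{[Ga-Zh]}] P. Gao and L. Zhao, Non-vanishing of quadratic twists of modular $L$-functions of prime-related moduli, arXiv:2205.01824.

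\item[{[Gro]}] B. H. Gross, Heights and the special values of $L$-series, CMS Conf. Proc. 7 (1987), 115--187.

\item[{[Ho-Luo]}] J. Hoffstein and W. Luo, Nonvanishing of $L$-series and the combinatorial sieve, Math. Res. Lett. 4 (1997), 435--444.

\item[{[Ja-La]}] H. Jacquet and R. P. Langlands, Automorphic Forms on $GL(2)$, Lecture Notes in Math. 114, Springer, 1970.

\item[{[Kr-Li 1]}] D. Kriz and C. Li, Goldfeld's conjecture and congruences between Heegner points, Forum Math. Sigma 7 (2019), e15.

\item[{[Kr-Li 2]}] D. Kriz and C. Li, Prime twists of elliptic curves, Math. Res. Lett. 26 (2019), 1187--1195.

\item[{[OA]}] OpenAI, Goldfeld's analytic density conjecture and the 2-converse for elliptic curves, preprint, 2026.

\item[{[Ono]}] K. Ono, Twists of elliptic curves, Compositio Math. 106 (1997), 349--360.

\item[{[On-Sk]}] K. Ono and C. Skinner, Non-vanishing of quadratic twists of modular $L$-functions, Invent. Math. 134 (1998), 651--660.

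\item[{[Smi]}] A. Smith, The Birch and Swinnerton-Dyer conjecture implies Goldfeld's conjecture, arXiv:2503.17619.

\item[{[Tay]}] R. Taylor, On Galois representations associated to Hilbert modular forms, Invent. Math. 98 (1989), 265--280.

\item[{[Wal]}] J.-L. Waldspurger, Sur les valeurs de certaines fonctions $L$ automorphes en leur centre de sym\'etrie, Compositio Math. 54 (1985), 173--242.

\item[{[YZZ]}] X. Yuan, S.-W. Zhang and W. Zhang, The Gross--Zagier Formula on Shimura Curves, Ann. of Math. Studies 184, Princeton Univ. Press, 2013.

\item[{[Zha 1]}] S.-W. Zhang, Heights of Heegner points on Shimura curves, Ann. of Math. 153 (2001), 27--147.

\item[{[Zha 2]}] S.-W. Zhang, Gross--Zagier formula for $GL_2$, Asian J. Math. 5 (2001), 183--290.

\end{description}

\end{document}
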